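\documentclass[aps,preprint,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\Sph}{\mathbb{S}}

\begin{document}
\title{Scale anomaly from short-range potentials, \\ and the universal propagator of operators with complex scaling dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Moroz computed the propagator of a composite operator with complex scaling dimension in the two-body inverse square problem and conjectured that its form is universal. We prove this, as a low-energy limit with a power-law error, for the three systems he proposed: three resonant bosons, mass-imbalanced fermions, and five bosons on a line. Bosonic mixtures are covered as well. The interactions are arbitrary bounded central potentials that decay as $r^{-2-\delta}$ or faster, are tuned to resonance and bind no subsystem. No zero-range, separable or adiabatic approximation is made. The poles of the propagator yield a proof of Efimov's geometric law for the individual energy levels of such potentials, together with the existence of the three-body parameter.
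\end{abstract}

\maketitle

\section{Introduction} \label{intro}
Resonantly interacting particles are described at low energies by nonrelativistic conformal field theory \cite{Nishida}. In some few-body sectors the symmetry is anomalous. A composite operator ${\cal O}$ then has complex scaling dimensions $\Delta_\pm=\frac{D+2}{2}\pm i\theta$, where $D$ is the dimension of space, and the Efimov effect occurs \cite{Efimov,BH}. For two particles with an overcritical inverse square potential, Moroz \cite{Moroz} found the renormalized propagator
\beq \label{moroz}
iG^{ren}_{\cal O}(\omega,\vec p)=i\tan\left(\theta\ln\frac{\sqrt{-z}}{\zeta_*}\right),\qquad z=\omega-\frac{\vec p^{\,2}}{2M_{tot}}+i\epsilon,
\eeq
where $M_{tot}$ is the total mass and the scale $\zeta_*$ is put in through a boundary condition. He conjectured that Eq.~\eqref{moroz} is universal and named three candidates: three bosons at unitarity, two-component fermions with unequal masses, and five bosons in one dimension at a four-body resonance \cite{Nishida1D}.

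With zero-range forces the hyperradius separates and obeys an inverse square equation \cite{Efimov,Castin}, so Eq.~\eqref{moroz} is built into the model. The substance of the conjecture is that it also emerges from microscopic Hamiltonians, where the variables do not separate and no boundary condition is at our disposal. The adiabatic hyperspherical method \cite{Nielsen} supports this at a formal level. Two-point functions of this type govern short-distance production rates \cite{HammerSon}, which for three bosons were recently computed numerically in effective field theory \cite{Backert}.

Much less has been proved. For short-range potentials it is known that there are infinitely many three-body levels \cite{Yafaev} and that the number of levels below $E<0$ is asymptotically proportional to $|\ln|E||$ \cite{Sobolev,BT}. This counting law does not imply that $E_{n+1}/E_n$ converges, nor that a scale $\zeta_*$ exists. The geometric law has been obtained in special models: with zero-range pair forces \cite{MF,FFT}, for a narrow resonance \cite{Gogolin}, and in the Born--Oppenheimer approximation \cite{BFT}. Refs.~\cite{FFT,BFT} stress that the results for potentials stop short of it. For five bosons on a line even the existence of infinitely many levels is listed as unproved in \cite{BBV}, and we know of no later proof.

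In this paper we derive Eq.~\eqref{moroz} from the microscopic Hamiltonian for all three systems. The main result is Eq.~\eqref{main}, and the geometric law \eqref{levels} follows from it. The proof combines Efimov's channel function \cite{Efimov} and the hyperspherical decomposition \cite{Nielsen} with an expansion around the complex fixed point of Moroz and Schmidt \cite{MS}. The weighted spaces are of the kind used in threshold expansions and in elliptic theory on cylinders \cite{JK}. What has to be supplied is control of all the other hyperspherical channels, uniformly down to zero energy.

Sections \ref{qm} and \ref{comp} define the models and the operators. The Green function is analyzed in Sec.~\ref{green} and the propagator is obtained in Sec.~\ref{prop}. Nonzero angular momenta are treated in Sec.~\ref{higher}, and Sec.~\ref{conc} concludes. Two appendices contain the proofs of the estimates.

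\section{Quantum mechanics with resonant short-range potentials} \label{qm}
We set $\hbar=1$, remove the center of mass of $N$ particles and use mass-scaled Jacobi coordinates $X\in\mathbb{R}^d$, with $d=(N-1)D$ and $R=|X|$. The Hamiltonian is
\beq
H=-\Delta_X+U(X),\qquad U=\sum_jV_j(|x_j|)+W(X).
\eeq
For each interacting cluster $j$ there is an orthogonal splitting $X=(x_j,y_j)$, where $x_j\in\mathbb{R}^3$ is the internal coordinate of the cluster. The term $W$ is an optional $N$-body force. The potentials are real and satisfy
\beq \label{decay}
|V_j(r)|\le C(1+r)^{-2-\delta},\qquad |W(X)|\le C(1+R)^{-2-\delta}
\eeq
for some $\delta>0$. Without loss of generality $\delta<1/2$.

We assume that no cluster is bound, i.e. $-\Delta_x+V_j\ge0$ on $\mathbb{R}^3$. The regular radial solution of $\Delta_x\varphi_j=V_j\varphi_j$ is then nodeless. Since $\int r|V_j|dr<\infty$, it can be normalized so that at infinity either $r\varphi_j\to1$ or $\varphi_j\to1$. In the first case the cluster is \emph{resonant}, and in the second it is \emph{nonresonant}. We consider the following systems:
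\begin{itemize}
\item[(a)] Three identical bosons in $D=3$ with a resonant pair potential ($d=6$).
\item[(b)] Two identical bosons or fermions of mass $M$ and a third particle of mass $m$ in $D=3$ ($d=6$). The unlike pairs are resonant. The like pair is nonresonant, for instance free.
\item[(c)] Five identical bosons in $D=1$. Every four of them interact through a resonant potential that depends on their hyperradius ($d=4$).
\end{itemize}
We work in a fixed symmetry sector, given by a subspace ${\cal K}\subset L^2(\Sph)$, where $\Sph$ is the unit sphere in $\mathbb{R}^d$. In (a) and (b) it consists of the functions with the proper exchange symmetry, angular momentum $L$ and $L_z=0$. In (c) it consists of the symmetric functions of even parity. The force $W$ is assumed to respect these symmetries.

Define $\alpha_j\in[0,\pi/2]$ by $|x_j|=R\sin\alpha_j$. The contact sets $\Sigma_j=\{\alpha_j=0\}\subset\Sph$ have codimension three. They are disjoint, because two clusters can collapse together only if all particles coincide.

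Put $\tau=\ln R$ and $\nu=(d-2)/2$, and write a wave function as $\Psi=R^{-\nu}u(\tau)$ with $u(\tau)\in{\cal K}$. Then $\int\Psi_1(H-z)\Psi_2\,d^dX$ becomes
\beq \label{form}
\begin{split}
q_z(u_1,u_2)&=\int d\tau\left[\langle\dot u_1,\dot u_2\rangle+\langle u_1,A_\tau u_2\rangle+\zeta^2e^{2\tau}\langle u_1,u_2\rangle\right],\\
A_\tau&=-\Delta_\Sph+\nu^2+R^2U,\qquad \zeta=\sqrt{-z}.
\end{split}
\eeq
A dot denotes $\partial_\tau$, the pairing $\langle u_1,u_2\rangle=\int_\Sph u_1u_2$ is bilinear, and $\|\cdot\|$ will denote the norm of $L^2(\Sph)$.

\section{Composite operator ${\cal O}=\psi\cdots\psi$} \label{comp}
The scaling dimension is fixed by the zero-range problem \cite{Efimov,Castin}. We call a sector \emph{overcritical} if for some $\theta>0$ there is a real $\Phi\in{\cal K}$, of the Faddeev form described below, such that
\beq \label{BP}
(-\Delta_\Sph+\nu^2)\Phi=-\theta^2\Phi,\qquad \partial_{\alpha_j}(\sin\alpha_j\,\Phi)\big|_{\alpha_j=0}=0.
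\eeq
The first equation holds away from the resonant contact sets, and the second (Bethe--Peierls) condition holds on them.

The Faddeev form is a sum of one component per resonant cluster, the components being related by particle exchange. For $d=4$ a component is $\cosh[\theta(\pi/2-\alpha_j)]/\sin\alpha_j$. For $d=6$ it is $p(\alpha_j)Y_{L0}(\hat y_j)/\sin2\alpha_j$, where
\beq
p''=\left[\theta^2+L(L+1)/\cos^2\alpha\right]p,\qquad p(\pi/2)=0.
\eeq
By convexity we may take $p>0$ on $[0,\pi/2)$. For $L=0$ one has $p=\sinh[\theta(\pi/2-\alpha)]$. Each component is smooth away from its own contact set. Two consequences will be needed:
\begin{itemize}
\item Near a resonant $\Sigma_j$, the function $\sin\alpha_j\,\Phi$ is smooth in $(\alpha_j,\hat x_j,\hat y_j)$ up to $\alpha_j=0$. Its boundary value is independent of $\hat x_j$ and is not identically zero.
\item If ${\cal K}$ contains the constants, then $\Phi>0$.
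\end{itemize}

For system (a) with $L=0$, for bosons in (b) with $L=0$, and for system (c), the Bethe--Peierls condition gives respectively the known equations \cite{Efimov,Nishida1D}
\beq
\begin{gathered}
\theta\cosh\frac{\pi\theta}{2}=\frac{8}{\sqrt3}\sinh\frac{\pi\theta}{6},\qquad
\theta\cosh\frac{\pi\theta}{2}=\frac{2\sinh\theta\xi}{\sin2\xi},\\
\theta\sinh\frac{\pi\theta}{2}=\frac{16}{\sqrt{15}}\cosh\left(\theta\arcsin\tfrac14\right),
\end{gathered}
\eeq
with $\sin\xi=M/(M+m)$. Comparing the two sides at small and large $\theta$ shows that each has a positive root. The first is $s_0\approx1.00624$ and the last is approximately $1.25$. For fermions in (b) the sector $L=1$ is overcritical when $M/m>13.607$ \cite{Efimov,Petrov}. The zero-energy solutions $R^{-\nu\pm i\theta}\Phi$ correspond to $\Delta_\pm=\frac{ND}{2}-\nu\pm i\theta=\frac{D+2}{2}\pm i\theta$.

In the microscopic theory the composite operator is a point-split product
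\beq
{\cal O}_\phi(t,\vec x)\propto\int d^dX\,\phi(X)\,\psi(t,\vec x_1)\cdots\psi(t,\vec x_N).
\eeq
Here $\vec x$ is the center of mass and species labels are suppressed. The profile $\phi$ is any real, compactly supported, square integrable function in the sector. Galilean invariance and particle number conservation give, with a suitable normalization, the Fourier transform of $\langle0|T{\cal O}_{\phi_1}{\cal O}^\dagger_{\phi_2}|0\rangle$ as
\beq \label{G12}
iG_{12}(z)=i\langle\phi_1|(z-H)^{-1}|\phi_2\rangle,
\eeq
with $z$ as in Eq.~\eqref{moroz}. If $H$ happens to have bound states at exactly zero energy, we take the profiles orthogonal to them. We shall see that there are at most finitely many such states.

The link between the zero-range function $\Phi$ and the true operator $A_\tau$ is proved in Appendix \ref{appA}. \emph{In every overcritical sector of (a)--(c) there are real unit vectors $\Phi_\tau\in{\cal K}$ and a number $\sigma>1$ such that for all large $\tau$}
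\beq \label{P1}
\|(A_\tau+\theta^2)\Phi_\tau\|+\|\dot\Phi_\tau\|\le Ce^{-\delta\tau},
\eeq
\beq \label{P2}
\langle\bar w,A_\tau w\rangle\ge\sigma^2\|w\|^2\qquad\text{for all } w\in{\cal K}\cap H^1(\Sph)\text{ with }\langle\Phi_\tau,w\rangle=0.
\eeq
We choose the unit of length so that both hold for $\tau\ge0$. Sections \ref{green} and \ref{prop} use only these two estimates, the boundedness of $U$, and $d\ge3$.

\section{Energy Green function} \label{green}
Fix $\epsilon_0>0$ and an exponent
\beq
0<\gamma<\min(\delta/2,\,\sigma-1).
\eeq
From now on $\zeta$ is small and $|\arg\zeta|\le\pi/2-\epsilon_0$. This region includes the negative energy axis. We write $\ell=\ln(1/|\zeta|)$, and $C$ denotes constants independent of $\zeta$. We also fix a smooth real step $\eta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\subsection{Separation of the overcritical channel}
For $\tau\ge0$ let $f(\tau)=\langle\Phi_\tau,u(\tau)\rangle$ and decompose
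\beq
u=f\Phi+w.
\eeq
In this section $f\Phi$ stands for $f(\tau)\Phi_\tau$ when $\tau\ge0$ and for $f(0)e^\tau\Phi_0$ when $\tau<0$. Thus $w$ is orthogonal to $\Phi_\tau$ for $\tau\ge0$ and is unconstrained for $\tau<0$. With $\Lambda=\sup|U|$ define
\beq
q^\perp(w_1,w_2)=q_0(w_1,w_2)+\Lambda\int_{-\infty}^0e^{2\tau}\langle w_1,w_2\rangle d\tau.
\eeq
The integrand of $q^\perp(\bar w,w)$ is at least $\|\dot w\|^2+\sigma^2\|w\|^2$ for $\tau>0$, and at least $\|\dot w\|^2+\|\nabla_\Sph w\|^2+\nu^2\|w\|^2$ for $\tau<0$. We use the norms
\beq
\begin{gathered}
\|u\|_0^2=\int_0^\infty(|\dot f|^2+|f|^2)d\tau+q^\perp(\bar w,w),\qquad \|u\|_a=\|e^{a\tau_+}u\|_0,\\
\|u\|_{\cal D}^2=\|u\|_0^2+|\zeta|^2\int_0^\infty e^{2\tau}\|u\|^2d\tau,
\end{gathered}
\eeq
where $\tau_+=\max(\tau,0)$. They control the $H^1$ norm on bounded intervals of $\tau$.

Call the corresponding Hilbert spaces ${\cal V}_a$ and ${\cal D}$. Functions vanishing at large $\tau$ are dense in them. The space ${\cal D}$ is the form domain of $H$, and only its norm depends on $\zeta$. Sources are linear functionals, and ${\cal S}_a=({\cal V}_{-a})^*$ is the space of sources decaying like $e^{-a\tau}$. A profile acts as the source $\phi(u)=\int\phi\Psi\,d^dX$, which lies in every ${\cal S}_a$. We regard a bilinear form as a map from functions to sources, and write $u\otimes u$ for the map $S\mapsto S(u)u$.

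We compare $q_z$ with the decoupled form
\beq \label{ref}
\begin{split}
q^c_z(u_1,u_2)={}&\int_0^\infty\left[\dot f_1\dot f_2+(\zeta^2e^{2\tau}-\theta^2)f_1f_2\right]d\tau+c(\zeta)f_1(0)f_2(0)\\
&+q^\perp(w_1,w_2)+\zeta^2\int e^{2\tau}\langle w_1,w_2\rangle d\tau,
\end{split}
\eeq
where $c(\zeta)=\zeta I'_{i\theta}(\zeta)/I_{i\theta}(\zeta)=i\theta+O(\zeta^2)$. The complex contact term places the channel $f$ at a complex fixed point in the sense of \cite{MS}.

Let $P=q_0-q_0^c$ and $\varrho=(A_\tau+\theta^2)\Phi_\tau$. Using $\langle\Phi_\tau,\dot\Phi_\tau\rangle=0$ and $\langle\Phi_\tau,\dot w\rangle=-\langle\dot\Phi_\tau,w\rangle$, the integrand of $P$ for $\tau>0$ is
\beq
\tfrac12f_1f_2\left(\|\dot\Phi_\tau\|^2+\langle\Phi_\tau,\varrho\rangle\right)+f_1\langle\dot\Phi_\tau,\dot w_2\rangle-\dot f_1\langle\dot\Phi_\tau,w_2\rangle+f_1\langle\varrho,w_2\rangle+(1\leftrightarrow2).
\eeq
The rest of $P$ consists of the $\Lambda$ term and of finite-rank terms containing $f_i(0)$. By Eq.~\eqref{P1}, $P$ is bounded from ${\cal V}_a$ to ${\cal S}_{a+\delta}$. Every term has an undifferentiated factor, so Rellich's theorem applies on bounded intervals of $\tau$. The tails are small in norm because $2\gamma<\delta$. Hence \emph{$P$ is compact from ${\cal V}_{-\gamma}$ to ${\cal S}_\gamma$}. The remainder $q_z-q_z^c-P$ involves only terms with $f_i(0)$ and is $O(\zeta^2)$ as a map ${\cal D}\to{\cal D}^*$.

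\subsection{Green function at the complex fixed point}
The radial part of Eq.~\eqref{ref} has the boundary condition $\dot f(0)=cf(0)$. Its Green function is
\beq \label{kernel}
k_z(\tau,\tau')=I_{i\theta}(\zeta e^{\tau_<})K_{i\theta}(\zeta e^{\tau_>}),
\eeq
which has no poles. At zero energy we choose $k_0(\tau,\tau')=e^{-i\theta|\tau-\tau'|}/2i\theta$. Let ${\cal G}_z=(q^c_z)^{-1}$ for $z\neq0$, and let ${\cal G}_0$ act as $k_0$ on the radial part and as $(q^\perp)^{-1}$ on the rest. Define
\beq
u_\pm=e^{\pm i\theta\tau}\Phi,\qquad \lambda=\frac{\Gamma(1-i\theta)}{\Gamma(1+i\theta)}\left(\frac{\zeta}{2}\right)^{2i\theta}.
\eeq
Note that $q_0^cu_+=0$, and that $\lambda$ and $1/\lambda$ are bounded. In Appendix \ref{appB} we prove
\begin{align}
&{\cal G}_0S=\frac{S(u_+)}{2i\theta}u_-+\tilde u,\qquad \|\tilde u\|_a\le C\|S\|_{{\cal S}_a}\quad(0<a<\sigma), \label{E1}\\
&\|{\cal G}_z\|_{{\cal D}^*\to{\cal D}}\le C\ell, \label{E2}\\
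&{\cal G}_z={\cal G}_0-\frac{\lambda}{2i\theta}u_+\otimes u_++O(|\zeta|^\gamma\ell)\quad\text{as a map }{\cal S}_\gamma\to{\cal V}_{-\gamma}. \label{E3}
\end{align}

\subsection{Bound states at threshold}
Let ${\cal N}$ be the space of $u\in{\cal V}_0$ with $q_0u=0$. For such $u$ the function $u+{\cal G}_0Pu$ is annihilated by $q_0^c$. Its $w$ part vanishes by positivity of $q^\perp$, and its radial part is a multiple of $e^{i\theta\tau}$. By Eq.~\eqref{E1} this radial part is also a multiple of $e^{-i\theta\tau}$ plus a square integrable function. Both multiples must vanish, so
\beq
u=-{\cal G}_0Pu,\qquad P(u_+,u)=0.
\eeq
Compactness of $P$ shows that ${\cal N}$ is finite-dimensional. Moreover, Eq.~\eqref{E1} shows that $u\in{\cal V}_a$ implies $u\in{\cal V}_{a'}$ whenever $a'\le a+\delta$ and $a'<\sigma$. After finitely many steps $u\in{\cal V}_{1+\gamma}\subset{\cal D}$. Thus ${\cal N}$ is precisely the kernel of $H$ in our sector.

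These states can be removed as follows. Take a real orthonormal basis $\Psi_s$ of ${\cal N}$ and real, compactly supported $L^2$ functions $\chi_s$ in the sector with $\chi_s(\Psi_{s'})=\delta_{ss'}$. Set
\beq
\hat q_z(u_1,u_2)=q_z(u_1,u_2)+\sum_s\left[\chi_s(u_1)\chi_s(u_2)-\zeta^2\Psi_s(u_1)\Psi_s(u_2)\right].
\eeq
Suppose $z\ne0$ and $\hat q_zu=\phi$ with $\phi\perp{\cal N}$. Testing with $\Psi_s$ gives $\chi_s(u)=0$, and then the component of $u$ orthogonal to ${\cal N}$ solves $(H-z)\Psi=\phi$. Conversely, every solution of the latter equation is orthogonal to ${\cal N}$ and has a unique shift by ${\cal N}$ on which all $\chi_s$ vanish. Therefore $\hat q_z$ and $H-z$ have kernels of equal dimension, and $G_{12}=-\phi_1(\hat q_z^{-1}\phi_2)$.

The inequality $|\zeta|e^{2\tau}\le|\zeta|^\gamma e^{(1+\gamma)\tau}(1+|\zeta|e^\tau)$ and ${\cal N}\subset{\cal V}_{1+\gamma}$ give $|\zeta\Psi_s(u)|\le C|\zeta|^\gamma\|u\|_{\cal D}$. Let $\hat P$ be $P$ plus the $\chi_s$ terms. It is again compact, and
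\beq \label{split}
\hat q_z=q_z^c+\hat P+{\cal E}_z,\qquad\|{\cal E}_z\|_{{\cal D}\to{\cal D}^*}\le C|\zeta|^{2\gamma}.
\eeq

\subsection{The zero-energy solution and its phase}
Let $u=a_+u_++a_-u_-+\tilde u$, with $\tilde u\in{\cal V}_\gamma$, solve $\hat q_0u=0$. Test this equation with $\eta(\tau-T)\bar u$ for large $T$. Since $\hat q_0$ has real coefficients, the imaginary part is
\beq
\int\dot\eta(\tau-T)\,{\rm Im}\langle\bar u,\dot u\rangle\,d\tau=0.
\eeq
As $T\to\infty$ this becomes the flux conservation law $|a_+|=|a_-|$. If $a_\pm=0$, testing with $\Psi_s$ gives $\chi_s(u)=0$. Then $u\in{\cal N}$, and hence $u=0$.

By Eq.~\eqref{E1}, an element of the kernel of $1+{\cal G}_0\hat P$ in ${\cal V}_{-\gamma}$ is such a solution with $a_+=0$, so it vanishes. By the Fredholm alternative \emph{$1+{\cal G}_0\hat P$ is invertible}. The function
\beq
u_0=(1+{\cal G}_0\hat P)^{-1}u_+=u_++b\,u_-+\tilde u,\qquad b=-\frac{\hat P(u_+,u_0)}{2i\theta},
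\eeq
solves $\hat q_0u_0=0$. Flux conservation gives $b=e^{-2i\beta}$ with real $\beta$.

Put $u_*=\frac12e^{i\beta}u_0$. Its imaginary part is a solution with $a_\pm=0$, so $u_*$ is real. Testing with $\Psi_s$ gives $\chi_s(u_*)=0$. We have thus constructed a real solution of $H\Psi_*=0$,
\beq \label{psistar}
\Psi_*=R^{-\nu}\left[\cos(\theta\ln R+\beta)\,\Phi_\tau+\tilde u_*\right]\quad(R\ge1),\qquad\tilde u_*\in{\cal V}_\gamma.
\eeq
Its phase defines the momentum scale of the anomaly, up to powers of $e^{\pi/\theta}$:
\beq \label{zetastar}
\theta\ln\zeta_*=\beta+\theta\ln2+\arg\Gamma(1+i\theta).
\eeq
With this definition $\lambda b=(\zeta/\zeta_*)^{2i\theta}$.

\section{Few-particle propagator $iG_{\cal O}$} \label{prop}
By Eqs.~\eqref{E2} and \eqref{split}, $q^c_z+{\cal E}_z$ can be inverted by a Neumann series, and its inverse differs from ${\cal G}_z$ by $O(|\zeta|^{2\gamma}\ell^2)$. Together with Eq.~\eqref{E3} this gives, as maps ${\cal S}_\gamma\to{\cal V}_{-\gamma}$,
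\beq
(q_z^c+{\cal E}_z)^{-1}={\cal T}_z-\frac{\lambda}{2i\theta}u_+\otimes u_+,\qquad{\cal T}_z={\cal G}_0+O(|\zeta|^\gamma\ell).
\eeq
The operator ${\cal T}_z$ is symmetric and analytic in $\zeta$. For small $\zeta$ the operator $1+{\cal T}_z\hat P$ is invertible, and we set
\beq
u_z=(1+{\cal T}_z\hat P)^{-1}u_+,\qquad b_z=-\frac{\hat P(u_+,u_z)}{2i\theta},\qquad{\cal R}_z=(1+{\cal T}_z\hat P)^{-1}{\cal T}_z.
\eeq
These differ from their zero-energy values $u_0$, $b$ and ${\cal R}_0$ by $O(|\zeta|^\gamma\ell)$.

For $S\in{\cal S}_\gamma$, the equation $\hat q_zu=S$ in ${\cal D}$ is equivalent to $u=(q_z^c+{\cal E}_z)^{-1}(S-\hat Pu)$ in ${\cal V}_{-\gamma}$, because the right-hand side always lies in ${\cal D}$. In turn this is equivalent to
\beq
u={\cal R}_zS-\frac{\lambda\kappa}{2i\theta}u_z,\qquad\kappa=S(u_+)-\hat P(u_+,u).
\eeq
Insert the first equation into the second. Since ${\cal R}_z$ is symmetric and ${\cal R}_z\hat Pu_+=u_+-u_z$, we obtain $(1+\lambda b_z)\kappa=S(u_z)$. Hence $z$ is an eigenvalue exactly when $1+\lambda b_z=0$, and it is then simple. Otherwise
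\beq \label{krein}
\hat q_z^{-1}={\cal R}_z-\frac{\lambda}{2i\theta}\,\frac{u_z\otimes u_z}{1+\lambda b_z}.
\eeq

Write $\lambda b_z=e^{2i\Theta}$, so that $\Theta=\theta\ln(\zeta/\zeta_*)+\frac{1}{2i}\ln(b_z/b)$. We have
\beq
\frac{\lambda}{1+\lambda b_z}=\frac{1+i\tan\Theta}{2b_z},\qquad u_0\otimes u_0=4b\,u_*\otimes u_*.
\eeq
Substitution into Eq.~\eqref{krein} completes the proof of our main result.

\emph{In every overcritical sector of the systems (a)--(c), for all potentials and profiles admitted in Secs.~\ref{qm} and \ref{comp}, and for all sufficiently small $\zeta=\sqrt{-z}$ with $|\arg\zeta|\le\pi/2-\epsilon_0$,}
\beq \label{main}
\boxed{\;G_{12}(z)=B_{12}+\varepsilon_1+(Z_{12}+\varepsilon_2)\tan\left(\theta\ln\frac{\zeta}{\zeta_*}+\varepsilon_3\right),\qquad Z_{12}=\frac{\langle\phi_1|\Psi_*\rangle\langle\phi_2|\Psi_*\rangle}{\theta}.\;}
\eeq
\emph{Here $B_{12}$ is a constant, and the $\varepsilon_i$ are analytic functions of $\zeta$ bounded by $C|\zeta|^\gamma\ln(1/|\zeta|)$. The scale $\zeta_*$ and the function $\varepsilon_3$ do not depend on the profiles.}

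Equation \eqref{main} is an identity of meromorphic functions, so it remains valid arbitrarily close to the poles. The constant $B_{12}$ is real because $G_{12}$ is real on the negative axis. We now list the consequences.
\begin{itemize}
\item {\bf Universality.} Take $\phi_1=\phi_2=\phi$ with $Z\ne0$ and drop the indices. Such profiles exist because $\Psi_*\notin{\cal N}$. For every $z\notin[0,\infty)$ that is not a pole of the tangent,
\beq \label{limit}
iG^{ren}_{\cal O}\equiv i\lim_{n\to\infty}\frac{G(e^{-2\pi n/\theta}z)-B}{Z}=i\tan\left(\theta\ln\frac{\sqrt{-z}}{\zeta_*}\right).
\eeq
This is Eq.~\eqref{moroz}. The subtraction and the rescaling that serve as a prescription in \cite{Moroz} appear here as the finite constants $B$ and $Z$. The matrix $Z_{12}$ has rank one, so all profiles give the same low-energy operator up to a factor.

\item {\bf Energy levels.} Eigenvalues are the solutions of $\Theta=\pi(\frac12-n)$ with integer $n$. Rouch\'e's theorem in the variable $\ln\zeta$ gives exactly one solution for each large $n$, and it is real because $H$ is self-adjoint. Hence all sufficiently shallow negative levels of the sector are simple and, with a suitable origin for $n$, are given by
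\beq \label{levels}
E_n=-\zeta_*^2\exp\left(-\frac{2\pi n}{\theta}+\frac{\pi}{\theta}\right)\left[1+O\left(ne^{-\pi\gamma n/\theta}\right)\right].
\eeq
In particular $E_{n+1}/E_n\to e^{-2\pi/\theta}$ exponentially fast. The limit of $e^{2\pi n/\theta}E_n$, which defines the three-body parameter, exists and is determined by the zero-energy phase through Eq.~\eqref{zetastar}. This holds whether or not $H$ has bound states at threshold.

\item {\bf Residues.} Cauchy's estimate shows that $\zeta\partial_\zeta\varepsilon_3$ obeys the same bound as $\varepsilon_3$ on the positive $\zeta$ axis. The normalized bound states therefore satisfy
\beq
|\langle\phi|E_n\rangle|^2=\frac{2|E_n|}{\theta}\left[Z+O\left(ne^{-\pi\gamma n/\theta}\right)\right].
\eeq

\item {\bf Continuum.} Write $G(z)=\int d\rho(E)/(z-E)$. Pointwise convergence of Herglotz functions implies convergence of their measures on bounded intervals whose endpoints are not atoms of the limit. The tangent in Eq.~\eqref{limit} is bounded along the imaginary $z$ axis, so its measure has no atom at zero. Taking its imaginary part at $\zeta=-i\sqrt\omega$, we find for $E\to0^+$
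\beq \label{cut}
\rho\big((0,E]\big)=\frac{Z}{\pi}\int_0^E\frac{\sinh\pi\theta\;d\omega}{\cosh\pi\theta+\cos\left(\theta\ln(\omega/\zeta_*^2)\right)}+o(E).
\eeq

\item {\bf Inverse square tails.} For two particles with a bounded central potential whose tail is inverse square up to $O(r^{-2-\delta})$, let ${\cal K}$ be spanned by one real spherical harmonic in an overcritical partial wave. Then Eq.~\eqref{P1} is immediate and Eq.~\eqref{P2} is empty. Thus Eq.~\eqref{main} also contains the result of \cite{Moroz}, for any such regularization.
\end{itemize}

\section{Sectors with higher angular momentum} \label{higher}
Nothing above was restricted to $L=0$. In particular, Eqs.~\eqref{main} and \eqref{levels} apply to the p-wave operator of two heavy fermions and a light particle. By rotational invariance the propagator is proportional to the unit matrix in $L_z$, and each level is $(2L+1)$-fold degenerate.

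For three identical bosons we now show that all sectors with $L\ge1$ together contain only finitely many negative levels. Let $\Phi_\tau$ be the $L=0$ function of Appendix \ref{appA}. It is positive and comparable to the weight $J_\tau$ used there. By Eq.~\eqref{pointwise},
\beq
A_\tau\Phi_\tau=(-s_0^2+e_\tau)\Phi_\tau,\qquad|e_\tau|\le C(1+\min_j|x_j|)^{-\delta}.
\eeq
For $u=\Phi_\tau v$, integration by parts gives
\beq
\langle\bar u,A_\tau u\rangle=\int_\Sph\Phi_\tau^2\left[|\nabla v|^2+(e_\tau-s_0^2)|v|^2\right].
\eeq
By Eq.~\eqref{trace} the term with $e_\tau$ is at most $CR^{-\delta}\int\Phi_\tau^2(|\nabla v|^2+|v|^2)$ in absolute value.

On the unit sphere $|\vec Lv|\le|x||\nabla_xv|+|y||\nabla_yv|\le|\nabla v|$, and $\Phi_\tau$ is rotationally invariant. If $u$ has no $L=0$ component, it follows that $\int\Phi_\tau^2|\nabla v|^2\ge\|\vec Lu\|^2\ge2\|u\|^2$. Since $s_0^2<2$, there is a $T$ such that $A_\tau\ge0$ on all these functions for $\tau\ge T$. The form $q_0$ is then bounded below by its part from $\tau<T$. That part is coercive up to a compact term, so its negative subspace is finite-dimensional.

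The essential spectrum of $H$ is $[0,\infty)$ by the HVZ theorem \cite{RS}. Consequently Eq.~\eqref{levels} with $\theta=s_0$ describes the \emph{complete} sequence of negative three-boson levels, apart from finitely many.

\section{Conclusions} \label{conc}
We have proved that the propagator \eqref{moroz} is the low-energy limit of the exact few-body propagator in the three systems proposed in \cite{Moroz} and in bosonic mixtures. The microscopic potentials enter the limit only through the phase of one zero-energy wave function. The same argument proves the geometric law for individual levels, which strengthens the counting asymptotics previously available for short-range potentials. For five bosons on a line it also establishes the Efimov effect predicted in \cite{Nishida1D}. Any other Hamiltonian with a bounded potential that satisfies Eqs.~\eqref{P1} and \eqref{P2} is covered as well.

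The result has limits. On the positive energy axis we control the integrated spectral weight \eqref{cut} but not its pointwise density. We do not claim that the exponent $\gamma$ is optimal. Hard cores, sectors with several overcritical channels, and potentials with deep two-body bound states are not treated.

\appendix
\section{Hyperangular estimates} \label{appA}
\subsection{The channel function}
Let $g_j=r\varphi_j$ for a resonant cluster and $g_j=\varphi_j$ for a nonresonant one. In the first case $g_j''=V_jg_j$, so $g_j'=-\int_r^\infty V_jg_j$, and $g_j$ is comparable to $\min(r,1)$. In the second case $g_j'=r^{-2}\int_0^rs^2V_jg_j\,ds$, and $g_j$ is comparable to $1$. In both cases Eq.~\eqref{decay} gives
\beq \label{gbound}
|g_j-1|+\frac{r|g_j'|+r^2|g_j''|}{g_j}\le C(1+r)^{-\delta}.
\eeq
Choose a small $\alpha_0$ such that the sets $\alpha_j<2\alpha_0$ are disjoint. We call $\{\alpha_j<\alpha_0\}$ the tube around $\Sigma_j$. Normalize $\|\Phi\|=1$ and introduce a Jastrow factor:
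\beq
g_\tau=1+\sum_j\eta\left(\frac{\alpha_j}{\alpha_0}-1\right)\left[g_j(R\sin\alpha_j)-1\right],\qquad\Phi_\tau=\frac{g_\tau\Phi}{\|g_\tau\Phi\|}.
\eeq
The factor $g_\tau$ is invariant under the symmetries, so $\Phi_\tau\in{\cal K}$.

Inside a tube we drop the index $j$ and put $r=R\sin\alpha$. The measure on $\Sph$ is $\sin^2\alpha\cos^{d-4}\alpha\,d\alpha\,d\hat x\,d\hat y$, and therefore
\beq
\Delta_\Sph\,g(r)=(R^2-r^2)\left(g''+2g'/r\right)-(d-3)rg'.
\eeq
The equation for $g$ then gives, for any function $F$,
\beq \label{identity}
(-\Delta_\Sph+R^2V)(gF)=-g\Delta_\Sph F+\left[r^2Vg+(d-3)rg'\right]F-2rg'\cot\alpha\;{\cal L}F.
\eeq
Here ${\cal L}F=\partial_\alpha(\sin\alpha\,F)/\sin\alpha$ in a resonant tube and ${\cal L}F=\partial_\alpha F$ in a nonresonant one.

Take $F=\Phi$. Then ${\cal L}\Phi$ is bounded: in a resonant tube by Eq.~\eqref{BP}, and in a nonresonant one by smoothness. The other potentials contribute $R^2(U-V)=O(R^{-\delta})$. Outside the tubes $R^2U$, $g_\tau-1$ and the first two derivatives of $g_\tau$ are all $O(R^{-\delta})$. With $\alpha=\min_j\alpha_j$ we conclude from Eq.~\eqref{gbound} that
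\beq \label{pointwise}
|(A_\tau+\theta^2)(g_\tau\Phi)|+|\dot g_\tau\Phi|\le C(1+R\sin\alpha)^{-\delta}\frac{g_\tau}{\sin\alpha}.
\eeq
No distribution supported on the contact sets arises, because $g_\tau\Phi$ is Lipschitz and these sets have codimension three. The squared $L^2$ norm of the right-hand side is at most $C\int_0^1(1+R\alpha)^{-2\delta}d\alpha\le CR^{-2\delta}$. Since $g_\tau\Phi\to\Phi$ in $L^2$, Eq.~\eqref{P1} follows.

\subsection{The gap}
We prove Eq.~\eqref{P2} with some $\sigma>\nu$. This suffices because $\nu\ge1$ in (a)--(c).

Let $J$ be a positive function on $\Sph$ that is invariant under the symmetries and smooth away from the resonant contact sets. We take $J=1/\sin\alpha$ in the resonant tubes and $J=1$ in the nonresonant ones. Then $J_\tau=g_\tau J$ is positive and Lipschitz. In the tubes ${\cal L}J=0$, and $\Delta_\Sph J/J$ equals $d-3$ or $0$. By Eqs.~\eqref{gbound} and \eqref{identity}, $Q_\tau=(A_\tau J_\tau)/J_\tau$ is bounded uniformly for large $\tau$ and tends almost everywhere to $Q=\nu^2-\Delta_\Sph J/J$. For $u=J_\tau v$ we have
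\beq \label{gs}
\langle\bar u,A_\tau u\rangle=\int_\Sph J_\tau^2\left(|\nabla v|^2+Q_\tau|v|^2\right).
\eeq
Let ${\mathfrak a}[v]=\int_\Sph J^2(|\nabla v|^2+Q|v|^2)$ be the limiting form, with no condition imposed at the contact sets.

In a tube the weight $\mu(\alpha)=J_\tau^2\sin^2\alpha$ is comparable to $\min(1,R\alpha)^2$ or to $\alpha^2$, and both are nondecreasing. For $\alpha<\alpha_0/2$ one has $|v(\alpha)|^2\le C\int_\alpha^{\alpha_0}(|v|^2+|\partial_\alpha v|^2)$. Multiplying by $\mu(\alpha)$ and integrating over the angles gives
\beq \label{trace}
\mu(\alpha)\int d\hat x\,d\hat y\,|v|^2\le C\int_\Sph J_\tau^2\left(|\nabla v|^2+|v|^2\right),
\eeq
uniformly in $\tau$. The same bound holds with $J$ in place of $J_\tau$.

Suppose the claim is false. Then there are $\tau_n\to\infty$ and unit vectors $u_n=J_{\tau_n}v_n\in{\cal K}$, orthogonal to $\Phi_{\tau_n}$, with $\limsup\langle\bar u_n,A_{\tau_n}u_n\rangle\le\nu^2$. By Eq.~\eqref{gs} the integrals $\int J_{\tau_n}^2|\nabla v_n|^2$ are bounded. Along a subsequence $v_n\to v$ weakly in $H^1$ and strongly in $L^2$, locally away from the contact sets. By Eq.~\eqref{trace} the region $\alpha<\epsilon$ carries at most $C\epsilon$ of $\|u_n\|^2$, so $u_n\to Jv$ in $L^2(\Sph)$. Lower semicontinuity gives
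\beq \label{limitv}
Jv\in{\cal K},\qquad\|Jv\|=1,\qquad\langle\Phi,Jv\rangle=0,\qquad{\mathfrak a}[v]\le\nu^2.
\eeq

The function $v_0=\Phi/J$ is Lipschitz. Away from the contact sets it solves $-\nabla\cdot(J^2\nabla v_0)+QJ^2v_0=-\theta^2J^2v_0$. Multiply by any $\bar v'$ with $\int J^2(|\nabla v'|^2+|v'|^2)<\infty$ and integrate over $\alpha>\epsilon$. By Eq.~\eqref{trace} the boundary term is at most $C\sqrt{\mu(\epsilon)}\,\sup_{\alpha=\epsilon}|\partial_\alpha v_0|$. This is $O(\epsilon)$, since $\partial_\alpha v_0=O(\epsilon)$ in a resonant tube and $\mu=O(\epsilon^2)$ in a nonresonant one. Hence ${\mathfrak a}(v',v_0)=-\theta^2\int J^2\bar v'v_0$. For any number $c$ it follows that
\beq \label{shift}
{\mathfrak a}[v-cv_0]={\mathfrak a}[v]-\theta^2|c|^2,\qquad\|J(v-cv_0)\|^2=1+|c|^2.
\eeq

In a resonant tube the limiting weight is $\mu=1$. The average of $v$ over $\hat x$ is therefore an $H^1$ function of $\alpha$ with values in $L^2(d\hat y)$, and it has a boundary value at $\alpha=0$. \emph{The symmetries leave only a one-dimensional space of such boundary values.} For $d=6$ the value on one contact set is a multiple of $Y_{L0}(\hat y)$, and exchange fixes it on the other resonant sets. For $d=4$ the ten contact points are equivalent under permutations and parity. The boundary value of $v_0$ is not zero, so we can choose $c$ such that all boundary values of $\tilde v=v-cv_0$ vanish.

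We claim that $\int J^2\alpha^{-2}|\tilde v|^2<\infty$. In a resonant tube this follows from the one-dimensional Hardy inequality for the $\hat x$ average, and from the Poincar\'e inequality on the $\hat x$ sphere for the remainder. In a nonresonant tube it is the three-dimensional Hardy inequality.

Cutting $\tilde v$ off at distance $\epsilon$ from the contact sets thus gives functions that converge to $\tilde v$ in the form norm. For these functions the substitution $h=J\tilde v$ turns ${\mathfrak a}$ into the free form. Passing to the limit, we find $h\in H^1(\Sph)$ and ${\mathfrak a}[\tilde v]=\|\nabla h\|^2+\nu^2\|h\|^2$. Equations \eqref{limitv} and \eqref{shift} now yield
\beq
\nu^2\ge{\mathfrak a}[v]=\|\nabla h\|^2+\nu^2+(\nu^2+\theta^2)|c|^2.
\eeq
Hence $c=0$, and $h=Jv$ is a nonzero constant in ${\cal K}$ orthogonal to $\Phi$. But $\Phi>0$ whenever ${\cal K}$ contains the constants. This contradiction proves Eq.~\eqref{P2}.

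\section{Estimates for the decoupled Green function} \label{appB}
\subsection{Proof of Eq.~\eqref{E1}}
The radial part of a source can be written as $S(f\Phi)=\int_0^\infty(S_0f+S_1\dot f)d\tau$ with $e^{a\tau}S_i\in L^2$. Applying $k_0$ and subtracting $S(u_+)e^{-i\theta\tau}/2i\theta$ leaves
\beq
\tilde f(\tau)=\int_\tau^\infty\left[\frac{\sin\theta(\tau-\tau')}{\theta}S_0(\tau')-\cos\theta(\tau-\tau')\,S_1(\tau')\right]d\tau'.
\eeq
Since $a>0$, Young's inequality bounds $e^{a\tau}\tilde f$ in $H^1$.

The other part $w\in{\cal V}_0$ solves $q^\perp w=S$, and we apply Agmon's method \cite{Agmon}. With $F=a\min(\tau_+,T)$,
\beq
{\rm Re}\,S(e^{2F}\bar w)=\|e^Fw\|_0^2-\int\dot F^2\|e^Fw\|^2d\tau\ge\left(1-\frac{a^2}{\sigma^2}\right)\|e^Fw\|_0^2.
\eeq
The left-hand side is at most $C\|S\|_{{\cal S}_a}\|e^Fw\|_0$, uniformly in $T$. Letting $T\to\infty$ gives $\|w\|_a\le C\|S\|_{{\cal S}_a}$.

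\subsection{Proof of Eq.~\eqref{E2}}
We use standard properties of Bessel functions \cite{DLMF}. For $|\arg x|\le\pi/2-\epsilon_0$ the functions $K_{i\theta}(x)$ and $xK'_{i\theta}(x)$ are bounded and decay exponentially. For bounded $x$,
\beq \label{bessel}
I_{\pm i\theta}(x)=\frac{(x/2)^{\pm i\theta}}{\Gamma(1\pm i\theta)}\left[1+O(x^2)\right],\qquad K_{i\theta}=\frac{\pi(I_{-i\theta}-I_{i\theta})}{2i\sinh\pi\theta},
\eeq
and the expansion may be differentiated.

Choose $C_0$ with $e^{2C_0}\ge2\theta^2+1$, and bound $|f(0)|^2$ by $\epsilon\int_0^1|\dot f|^2+C_\epsilon\int_0^1|f|^2$. Equation \eqref{ref} then gives
\beq \label{garding}
\|u\|_{\cal D}^2\le C\,{\rm Re}\left[e^{-i\arg\zeta}q_z^c(\bar u,u)\right]+C\int_0^{\ell+C_0}|f|^2d\tau.
\eeq
The last term is compact, so $q_z^c:{\cal D}\to{\cal D}^*$ is Fredholm of index zero.

If $q^c_zu=S$, testing with the Green function \eqref{kernel} gives $f(\tau)=S(k_z(\tau,\cdot)\Phi)$. For $\tau\le\ell+C_0$ the Bessel bounds imply $\|k_z(\tau,\cdot)\Phi\|_{\cal D}\le C\sqrt\ell$. The last integral in Eq.~\eqref{garding} is therefore at most $C\ell^2\|S\|^2_{{\cal D}^*}$, and $\|u\|_{\cal D}\le C\ell\|S\|_{{\cal D}^*}$. This proves both invertibility and Eq.~\eqref{E2}.

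\subsection{Proof of Eq.~\eqref{E3}}
From Eq.~\eqref{bessel} and $\Gamma(1+i\theta)\Gamma(1-i\theta)=\pi\theta/\sinh\pi\theta$ we get, for $\tau\ge0$,
\beq \label{kzero}
k_z(0,\tau)=\frac{e^{-i\theta\tau}-\lambda e^{i\theta\tau}}{2i\theta}+O\left(\min(1,|\zeta|^2e^{2\tau})\right),
\eeq
with the same error for the $\tau$ derivative. For every $z$, including $z=0$, the function $k_z(0,\cdot)\Phi$ solves the decoupled equation with the source $u\mapsto f(0)$.

Let $S\in{\cal S}_\gamma$ have unit norm, let $\tilde u$ be as in Eq.~\eqref{E1}, and write $\eta_\ell=\eta(\tau-\ell)$. The trial function
\beq
u_{app}=S(u_+)\,k_z(0,\cdot)\Phi+\eta_\ell\tilde u
\eeq
belongs to ${\cal D}$ and satisfies
\beq
q_z^cu_{app}-S=(q_z^c-q_0^c)(\eta_\ell\tilde u)-q_0^c\big((1-\eta_\ell)\tilde u\big).
\eeq
Both terms are $O(|\zeta|^\gamma)$ in ${\cal D}^*$. For the first, use $c(\zeta)-c(0)=O(\zeta^2)$ and the bound $|\zeta|^2e^{2\tau}\le C|\zeta|^\gamma e^{\gamma\tau_+}$ on the support of $\eta_\ell$. For the second, use $\|(1-\eta_\ell)\tilde u\|_0\le Ce^{-\gamma\ell}$.

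By Eq.~\eqref{E2}, $\|{\cal G}_zS-u_{app}\|_{\cal D}\le C|\zeta|^\gamma\ell$. By Eq.~\eqref{kzero}, $u_{app}$ differs from ${\cal G}_0S-\frac{\lambda}{2i\theta}S(u_+)u_+$ by $O(|\zeta|^\gamma)$ in ${\cal V}_{-\gamma}$. Since $\|\cdot\|_{-\gamma}\le C\|\cdot\|_{\cal D}$, Eq.~\eqref{E3} follows.

\begin{thebibliography}{99}
\bibitem{Nishida} Y.~Nishida and D.~T.~Son, Phys.\ Rev.\ D {\bf 76}, 086004 (2007).
\bibitem{Efimov} V.~Efimov, Phys.\ Lett.\ B {\bf 33}, 563 (1970); Nucl.\ Phys.\ A {\bf 210}, 157 (1973).
\bibitem{BH} E.~Braaten and H.-W.~Hammer, Phys.\ Rept.\ {\bf 428}, 259 (2006).
\bibitem{Moroz} S.~Moroz, ``Nonrelativistic scale anomaly, and composite operators with complex scaling dimensions,'' arXiv:1007.4635.
\bibitem{Nishida1D} Y.~Nishida and D.~T.~Son, ``Universal four-component Fermi gas in one dimension,'' arXiv:0908.2159.
\bibitem{Castin} F.~Werner and Y.~Castin, Phys.\ Rev.\ Lett.\ {\bf 97}, 150401 (2006); Phys.\ Rev.\ A {\bf 74}, 053604 (2006).
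\bibitem{Nielsen} J.~Macek, J.\ Phys.\ B {\bf 1}, 831 (1968); E.~Nielsen, D.~V.~Fedorov, A.~S.~Jensen and E.~Garrido, Phys.\ Rept.\ {\bf 347}, 373 (2001).
\bibitem{HammerSon} H.-W.~Hammer and D.~T.~Son, Proc.\ Natl.\ Acad.\ Sci.\ {\bf 118}, e2108716118 (2021).
\bibitem{Backert} T.~G.~Backert, S.~Dietz, H.-W.~Hammer, S.~K\"onig and D.~T.~Son, arXiv:2601.19408.
\bibitem{Yafaev} D.~R.~Yafaev, Mat.\ Sb.\ {\bf 94}, 567 (1974); Yu.~N.~Ovchinnikov and I.~M.~Sigal, Annals Phys.\ {\bf 123}, 274 (1979).
\bibitem{Sobolev} A.~V.~Sobolev, Commun.\ Math.\ Phys.\ {\bf 156}, 101 (1993); H.~Tamura, Nagoya Math.\ J.\ {\bf 130}, 55 (1993).
\bibitem{BT} G.~Basti and A.~Teta, arXiv:1702.08832.
\bibitem{MF} R.~A.~Minlos and L.~D.~Faddeev, Sov.\ Phys.\ JETP {\bf 14}, 1315 (1962).
\bibitem{FFT} D.~Fermi, D.~Ferretti and A.~Teta, ``Rigorous derivation of the Efimov effect in a simple model,'' arXiv:2306.12157.
\bibitem{Gogolin} A.~O.~Gogolin, C.~Mora and R.~Egger, arXiv:0802.0549.
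\bibitem{BFT} G.~Basti, D.~Ferretti and A.~Teta, arXiv:2601.20762.
\bibitem{BBV} S.~Barth, A.~Bitter and S.~Vugalter, arXiv:2010.08452.
\bibitem{MS} S.~Moroz and R.~Schmidt, Annals Phys.\ {\bf 325}, 491 (2010).
\bibitem{JK} A.~Jensen and T.~Kato, Duke Math.\ J.\ {\bf 46}, 583 (1979); R.~B.~Lockhart and R.~C.~McOwen, Ann.\ Scuola Norm.\ Sup.\ Pisa {\bf 12}, 409 (1985).
\bibitem{Petrov} D.~S.~Petrov, Phys.\ Rev.\ A {\bf 67}, 010703(R) (2003).
\bibitem{RS} M.~Reed and B.~Simon, ``Methods of Modern Mathematical Physics IV,'' Academic Press, 1978.
\bibitem{Agmon} S.~Agmon, ``Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations,'' Princeton University Press, 1982.
\bibitem{DLMF} F.~W.~J.~Olver {\it et al.} (eds.), ``NIST Handbook of Mathematical Functions,'' Cambridge University Press, 2010, Ch.~10.
\end{thebibliography}
\end{document}
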